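\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathbb H^n_c}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ric}{\operatorname{Ric}}

\title[The Yamabe equation on products with a compact factor]{Ground states and sharp Sobolev inequalities for the Yamabe equation on products with a compact factor}
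\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Yamabe constant of $M^m\times\R^n$ for every closed Einstein manifold $M$ of positive scalar curvature and all $m,n\geq2$, and we show that every minimizer depends only on the Euclidean variable. This proves the conjecture of Akutagawa, Florit and Petean for Einstein factors, in particular for $S^m\times\R^n$. We also prove the conjecture of Ammann, Dahl and Humbert that, among the products of $S^m$ with a space form of curvature $-c^2\in[-1,0]$, the flat factor gives the smallest Yamabe constant. Both results follow from one sharp Sobolev inequality, valid under a lower Ricci bound on $M$. Its proof completes a square in the compact directions and applies a sharp inequality with three norms in the remaining ones. As consequences we obtain new lower bounds for the Yamabe invariants of products and of manifolds obtained by surgery.
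\end{abstract}

\maketitle

\section{Introduction}

A nonlinear wave may be confined in some directions by the geometry of the space, and in the others only by its own attraction. A state of least energy can then either spread evenly over the confined directions or concentrate there as well. For the Yamabe equation on a Riemannian product, this alternative decides the constants that control the Yamabe invariant under products and surgery. We show that the first possibility occurs whenever the compact factor is a positive Einstein manifold.

More precisely, let $m,n\geq2$ and set
\[
N=m+n,\qquad p=\frac{2N}{N-2},\qquad a_N=\frac{4(N-1)}{N-2}.
\]
Let $(M,g)$ be a closed connected $m$-dimensional manifold of volume $|M|$ with $\Ric_g\geq(m-1)g$. We consider
\begin{equation}\label{problem}
-a_N\Delta u+m(m-1)u=N(N-1)|u|^{p-2}u\qquad\text{in }M\times\R^n.
\end{equation}
If $\Ric_g=(m-1)g$, this is the Yamabe equation of the product metric. A \emph{ground state} is a nonzero weak solution in $H^1(M\times\R^n)$ with least energy, equivalently with least $L^p$ norm.

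The exponent $p$ is critical on the product and subcritical on $\R^n$. By \cite{GNN,Kwong}, the equation
\begin{equation}\label{eqU}
-a_N\Delta U+m(m-1)U=N(N-1)U^{p-1}\qquad\text{in }\R^n
\end{equation}
has exactly one positive radial solution $U$ tending to zero at infinity, and every positive solution tending to zero is a translate of it. With $S^m$ the unit sphere, put
\[
Y_{m,n}:=N(N-1)\Big(|S^m|\int_{\R^n}U^p\,dx\Big)^{2/N}.
\]

The problem is motivated by conformal geometry. The Yamabe constant of an $N$-dimensional Riemannian manifold $\Sigma$ is
\[
Y(\Sigma)=\inf_{0\ne u\in C_c^\infty(\Sigma)}\frac{\int_\Sigma(a_N|\nabla u|^2+\operatorname{Scal}u^2)}{\|u\|_p^2}.
\]
For closed $\Sigma$, its supremum over all metrics is the Yamabe invariant $\sigma(\Sigma)$. Akutagawa, Florit and Petean \cite{AFP} proved that, if $g$ has positive scalar curvature and $(M',g')$ is any closed $n$-dimensional manifold, then
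\begin{equation}\label{AFPlimit}
\lim_{t\to\infty}Y(M\times M',g+tg')=Y(M\times\R^n).
\end{equation}
They computed the infimum over functions of the Euclidean variable alone, which equals $Y_{m,n}$ for $M=S^m$. The conjecture originating in their paper is that nothing is lost by this restriction when $g$ is a Yamabe metric. Its principal case is
\begin{equation}\label{conjA}
Y(S^m\times\R^n)=Y_{m,n}.
\end{equation}

The same constants appear in the surgery formula of Ammann, Dahl and Humbert \cite{ADH1}. Let $\Hc$ be the simply connected space form of curvature $-c^2$, so that $\mathbb H^n_0=\R^n$. If $\Sigma'$ is obtained from a closed $N$-manifold $\Sigma$ by a surgery of dimension $j\leq N-3$, then
\begin{equation}\label{surgery}
\sigma(\Sigma')\geq\min\{\sigma(\Sigma),\Lambda_{N,j}\},
\end{equation}
where $\Lambda_{N,0}=Y(S^N)$. By \cite{ADH2},
\begin{equation}\label{surgeryconstant}
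\Lambda_{N,j}\geq\inf_{0\leq c\leq1}Y(S^{N-j-1}\times\mathbb H_c^{j+1})
\end{equation}
if $1\leq j\leq N-4$ or $(N,j)\in\{(4,1),(5,2)\}$. These authors conjectured that the infimum is attained at $c=0$ and is given by \eqref{conjA}; see \cite{ADH1,ADH3}.

For $n=1$ the sphere product is conformally flat, and the Einstein case was settled by Petean \cite{Petean}. For $n\geq2$, to the best of our knowledge, neither conjecture was known for any pair $(m,n)$. Comparisons of isoperimetric profiles gave nonsharp bounds, such as $Y(S^2\times\R^2)\geq0.68\,Y(S^4)$ \cite{PR1,PR2}, whereas the conjectured ratio is about $0.965$. Other nonsharp bounds come from the product formula of \cite{ADH4}. Petean and Ruiz \cite{PR3} checked the linear stability of $U$ numerically in low dimensions, and Henry and Petean \cite{HP} studied the hyperbolic factors within the class of functions constant on $M$. For the related problem on $S^m\times\R$ with subcritical exponents, Dolbeault, Esteban and Loss first applied a sharp inequality on each line \cite{DEL12}, and later found the optimal symmetry range by a nonlinear flow \cite{DEL16}. The latter argument uses the explicit form of the one-dimensional solution. No such formula is available for $U$.

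Our approach starts from the proof by Li, Mederski and Zeng \cite{LMZ} of a sharp logarithmic Sobolev inequality with partial harmonic confinement. They write the deficit as a Euclidean deficit plus the squares $|\partial_{y_i}u+\beta_iy_iu|^2$ in the confined directions. The coefficients solve $\beta_i^2-\beta_i=\lambda_i$, where $\lambda_i$ are the trap constants, and the equality cases classify the ground states. We use the same scheme with the nonlinear square
\begin{equation}\label{introSquare}
\Big|\frac2{N-2}\nabla_Mu+|u|^{p/2-1}u\,\Xi\Big|^2,
\end{equation}
where $\Xi$ is a vector field on $M$. The algebraic equation for $\beta_i$ becomes a differential equation for $\Xi$.

What remains on each slice $\{\omega\}\times\R^n$ is an inequality between the energy and two norms, with exponents $p$ and $1+p/2$. This is the pair of exponents of Del Pino and Dolbeault \cite{DD}, but the additional $L^2$ term makes the optimal function nonexplicit. The main difficulty is to show that the corresponding least action satisfies a second order differential inequality; see Theorem~\ref{actionTheorem}. This inequality is exactly what a calibration on the sphere requires.

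Our first result is the following.

\begin{theorem}[Ground states]\label{groundStates}
Let $m,n\geq2$ and $\Ric_g\geq(m-1)g$. The ground states of \eqref{problem} are exactly the functions
\[
u(\omega,x)=\pm U(x-x_0),\qquad x_0\in\R^n.
\]
If $\Ric_g=(m-1)g$, then
\[
Y(M\times\R^n)=\Big(\frac{|M|}{|S^m|}\Big)^{2/N}Y_{m,n}.
\]
In particular, \eqref{conjA} holds.
\end{theorem}

It follows from our second result, which also covers the hyperbolic factors.

\begin{theorem}[Sharp Sobolev inequality]\label{sharp}
Let $m,n\geq2$, $0\leq c\leq1$ and $\Ric_g\geq(m-1)g$. Every real-valued $u\in H^1(M\times\Hc)$ satisfies
\begin{equation}\label{sharpIneq}
\int_{M\times\Hc}\Big(a_N|\nabla u|^2+\big(m(m-1)-c^2n(n-1)\big)u^2\Big)
\geq\Big(\frac{|M|}{|S^m|}\Big)^{2/N}Y_{m,n}\|u\|_p^2.
\end{equation}
For $c=0$, equality holds if and only if $u(\omega,x)=aU(x-x_0)$ with $a\in\R$ and $x_0\in\R^n$.
\end{theorem}

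Taking $M=S^m$ and using \eqref{surgery} and \eqref{surgeryconstant}, we obtain the conjecture of Ammann, Dahl and Humbert and its consequence for surgery.

\begin{corollary}[Surgery]\label{corSurgery}
For all $m,n\geq2$,
\[
\min_{0\leq c\leq1}Y(S^m\times\Hc)=Y(S^m\times\R^n)=Y_{m,n}.
\]
If $1\leq j\leq N-4$ or $(N,j)\in\{(4,1),(5,2)\}$, and $\Sigma'$ is obtained from a closed $N$-manifold $\Sigma$ by a surgery of dimension $j$, then
\[
\sigma(\Sigma')\geq\min\{\sigma(\Sigma),Y_{N-j-1,j+1}\}.
\]
\end{corollary}

Since $\operatorname{Scal}_g\geq m(m-1)$, Theorem~\ref{sharp} and \eqref{AFPlimit} also give a bound for products.

\begin{corollary}[Products]\label{corProducts}
If $\Ric_g\geq(m-1)g$ and $M'$ is any closed manifold of dimension $n\geq2$, then
\[
\sigma(M\times M')\geq\Big(\frac{|M|}{|S^m|}\Big)^{2/N}Y_{m,n}.
\]
\end{corollary}

\begin{remark}
The decimal values below are the numerical evaluations of $Y_{m,n}$ in \cite{AFP}. They play no role in the proofs.
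\begin{enumerate}[label={\rm(\roman*)}]
\item For every closed surface $M'$ we have $\sigma(S^2\times M')\geq Y_{2,2}\approx59.4$, while $Y(S^4)\approx61.6$. In particular this bound for $\sigma(S^2\times S^2)$ exceeds the value $\sigma(\mathbb{CP}^2)=12\sqrt2\,\pi\approx53.3$ found by LeBrun \cite{LeBrun}.
\item The lower bounds $38.9$, $56.6$ and $45.1$ of \cite{ADH3} for $\Lambda_{4,1}$, $\Lambda_{5,1}$ and $\Lambda_{5,2}$ become $Y_{2,2}\approx59.4$, $Y_{3,2}\approx78.2$ and $Y_{2,3}\approx75.4$. Every closed simply connected spin $5$-manifold is spin null-bordant, and so is obtained from $S^5$ by surgeries of dimension at most $2$ \cite{GL}. Its Yamabe invariant therefore lies between $\min\{Y_{2,3},Y_{3,2}\}\approx75.4$ and $Y(S^5)\approx79.0$.
\end{enumerate}
\end{remark}

Section~\ref{secSetting} sets up the minimization problem on a slice. In Section~\ref{secSlices} we compare the hyperbolic and Euclidean slices, prove uniqueness of the Euclidean minimizers, and establish the differential inequality for their action. Section~\ref{secSharp} contains the proofs of Theorems~\ref{sharp} and~\ref{groundStates}. Section~\ref{secFinal} discusses the borderline cases and the questions left open.

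\section{Functional setting}\label{secSetting}

In this section we introduce the constrained problem on $\Hc$ and rewrite its Euler--Lagrange equation in a convenient variable. Throughout,
\[
k=n-1,\qquad q=1+\frac p2=\frac{2(N-1)}{N-2},\qquad
\mu_c=\frac{m(m-1)-c^2nk}{2(N-1)},
\]
and
\[
\mu=\mu_0,\qquad \kappa^2=\frac{2\mu}{N-2}=\frac{m(m-1)}{(N-1)(N-2)},\qquad\kappa>0.
\]
The metric of $\Hc$ is $dr^2+\rho(r)^2g_{S^{n-1}}$, with $\rho=\sinh(cr)/c$, or $\rho=r$ if $c=0$. We write $\ell=\rho'/\rho$. Then $\ell'=c^2-\ell^2$, and $\Delta v=v''+k\ell v'$ for radial $v$.

For $u\in H^1(\Hc)$ define
\[
E_c(u)=\int\Big(\frac{4|\nabla u|^2}{(N-2)^2}+\frac{2\mu_c}{N-2}u^2\Big),\qquad
P(u)=\int|u|^p,\qquad Q(u)=\frac2{N-1}\int|u|^q.
\]
The bottom of the spectrum of $-\Delta$ on $\Hc$ is $c^2k^2/4$. Hence $E_c(u)\geq\lambda(c)\|u\|_2^2$, where $\lambda(c)$ is affine in $c^2$, with $\lambda(0)=\kappa^2$ and $\lambda(1)=(m-1)^2/(N-2)^2$. It follows that $E_c$ is equivalent to the squared $H^1$ norm, uniformly in $c\in[0,1]$. For $y,B>0$ set
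\begin{equation}\label{defH}
\cH_c(y,B):=\inf\{E_c(u)-BP(u):u\in H^1(\Hc),\ Q(u)=y\}.
\end{equation}
This is a nonincreasing function of $B$. The Euler--Lagrange equation of \eqref{defH} is that of $E_c+DQ-BP$ for some multiplier $D\in\R$, namely
\begin{equation}\label{equ}
-\frac2{N-2}\Delta u+\mu_cu+Du^{q-1}=\frac N2Bu^{p-1}.
\end{equation}

\begin{definition}
A \emph{profile} with parameters $(c,D,B)$ is a positive, radial, nonincreasing solution $u\in H^1(\Hc)$ of \eqref{equ}. It has \emph{index one} if the Hessian of $E_c+DQ-BP$ at $u$ is not negative definite on any two-dimensional space of radial functions.
\end{definition}

Since $2<q<p$ and $p$ is subcritical in dimension $n$, profiles are smooth and tend to zero. For $c=0$, every positive radial $H^1$ solution is a profile. Indeed, write the equation as $u''+ku'/r+f(u)=0$ and let $F(u)=\int_0^uf$. The function $u'^2/2+F(u)$ decreases to zero, so $F(u)\geq0$ at critical points of $u$. Since $uf(u)-qF(u)>0$ for $u>0$, every critical point is a strict local maximum.

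\begin{lemma}\label{existence}
The infimum in \eqref{defH} is attained by a profile of index one. For fixed $y$ and $B$, these minimizers are bounded in $H^1$ uniformly in $c\in[0,1]$.
\end{lemma}

\begin{proof}
By the P\'olya--Szeg\H o inequality on $\Hc$ \cite{Baernstein}, it suffices to consider nonnegative radial nonincreasing functions. A ball in $\Hc$ has at least the perimeter of a Euclidean ball of the same volume. Therefore the radial nonincreasing function $u^\sharp$ on $\R^n$ equimeasurable with $u$ satisfies
\begin{equation}\label{transplant}
\|\nabla u^\sharp\|_{L^2(\R^n)}\leq\|\nabla u\|_{L^2(\Hc)}.
\end{equation}
The Gagliardo--Nirenberg inequality now gives
\[
P(u)\leq C(y)\|\nabla u\|_2^{2n/(N+m-2)}\qquad\text{when }Q(u)=y,
\]
and $n<N+m-2$. A fixed compactly supported test function, suitably normalized, bounds $\cH_c(y,B)$ above uniformly in $c$. So minimizing sequences are bounded in $H^1$, uniformly in $c$. Being radial and nonincreasing, they are precompact in $L^q$ and $L^p$, and a minimizer exists. It solves \eqref{equ} and is positive by the strong maximum principle. The Hessian of $E_c+DQ-BP$ is nonnegative on the hyperplane $\ker Q'(u)$, so the index is one.
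\end{proof}

As in Obata's argument \cite{Obata}, we use the variable $v=u^{-2/(N-2)}$. Equation \eqref{equ} becomes
\begin{equation}\label{eqv}
\Delta v=\frac N2\,\frac{v'^2+B}{v}-\mu_cv-D.
\end{equation}
We put
\[
w=\frac{v'}v,\qquad d\nu=v^{-N}d\mathrm{vol},\qquad\av f=\int f\,d\nu.
\]
Thus $P(u)=\av1$ and $Q(u)=\frac2{N-1}\av v$.

\begin{lemma}\label{asymptotics}
Let $u$ be a profile with $0\leq c<1$. There is $\kappa_c>c$, with $\kappa_0=\kappa$, such that $w\to\kappa_c$ and $v''/v\to\kappa_c^2$ as $r\to\infty$. Moreover, $\rho^kv^{2-N}$ decays exponentially.
\end{lemma}

\begin{proof}
By \eqref{eqv}, the function $w\geq0$ solves
\[
w'=\frac{N-2}2w^2-k\ell w-\mu_c+\frac{NB}{2v^2}-\frac Dv.
\]
The coefficients converge to those of the polynomial $\frac{N-2}2w^2-kcw-\mu_c$. Its value at $w=c$ is $-\mu(1-c^2)<0$, so it has two roots $\kappa_-<c<\kappa_+$. A nonnegative solution defined for all large $r$ converges to one of them, and then $w'\to0$. The logarithmic derivative of $\rho^ku^2=\rho^kv^{2-N}$ tends to $kc-(N-2)\lim w$. This number is positive for $\kappa_-$ and negative for $\kappa_+$. Since $u\in L^2$, the limit is $\kappa_c:=\kappa_+$.
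\end{proof}

We shall repeatedly use Chebyshev's integral inequality. For a finite measure with positive density on $(0,\infty)$, two continuous square integrable nondecreasing functions have nonnegative covariance, and it is positive unless one of them is constant.

\section{Ground states on the slices}\label{secSlices}

We first identify two positive quantities attached to a profile and use them to reduce the hyperbolic slices to the Euclidean one. We then study the linearized equation for $c=0$ and obtain the properties of the least action.

For a profile with $0\leq c<1$, define
\[
K=\frac{m(m-1+kc^2)}{N-2},\qquad\gamma=\kappa^2(1-c^2)>0,
\]
and
\[
e=v''-\ell v',\qquad T=Nv''-\Delta v-D-Kv=(N-1)e+m\ell v'-D-Kv.
\]
When $D=0$, the function $T/v$ is a constant multiple of the radial component of the traceless Ricci tensor of $v^{-2}(g_{S^m}+g_{\Hc})$. We record the elementary relations
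\begin{equation}\label{constants}
K=2\mu_c+nc^2+\gamma=(N-1)\gamma+mc^2,\qquad
(N-2)K=2(N-1)\mu_c+Nkc^2.
\end{equation}

\begin{lemma}\label{positivity}
Let $u$ be a profile with $0\leq c<1$. Then
\begin{equation}\label{system}
e'+n\ell e=wT+\gamma v',\qquad T'=(N-1)wT-Nk\ell e.
\end{equation}
The functions $v'/\rho$ and $T$ are positive on $[0,\infty)$, and $e>0$ on $(0,\infty)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eqv}, and using it again to eliminate $v'^2+B$, we get
\begin{equation}\label{DeltaPrime}
(\Delta v)'=w\,(Nv''-\Delta v-D-2\mu_cv)=wT+(K-2\mu_c)v'.
\end{equation}
We also have $\Delta v=e+n\ell v'$ and $(\ell v')'=\ell e+c^2v'$. Together with \eqref{constants}, this gives the first equation in \eqref{system}. The second follows by differentiating $T=(N-1)e+m\ell v'-D-Kv$ and using $n(N-1)-m=Nk$.

The function $t=v'/\rho\geq0$ is smooth and even, and $e=\rho t'$. By \eqref{system},
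\[
t''+(n+1)\ell t'=(T/v+\gamma)\,t.
\]
A zero of $t$ in $[0,\infty)$ would be a double zero and would force $t\equiv0$. Since $v$ is not constant, $t>0$.

Next set $A=\rho^nv^{1-N}e$ and
\[
f=T+\gamma v-(N-1)e=m\ell v'-D-(K-\gamma)v.
\]
Then
\[
A'=\rho^nv^{1-N}wf,\qquad f'=m\ell e-(N-2)\gamma v'.
\]
We have $A(0)=0$, and $A>0$ for large $r$ because $e/v\to\kappa_c(\kappa_c-c)>0$. If $A\leq0$ at some positive radius, then $A$ has a nonpositive minimum at some $r_1>0$. There $f(r_1)=0$ and $f'(r_1)<0$, so $r_1$ is a strict local maximum of $A$. This contradiction shows that $e>0$.

Finally, $(v^{1-N}T)'=-Nk\ell v^{1-N}e<0$, and $v^{1-N}T\to0$ by Lemma~\ref{asymptotics}. Hence $T>0$.
\end{proof}

\begin{lemma}\label{comparison}
For all $c\in[0,1]$ and $y,B>0$ we have $\cH_c(y,B)\geq\cH_0(y,B)$.
\end{lemma}

\begin{proof}
Fix $y$ and $B$ and omit them from the notation. In the coordinate $\rho$, the metric is $J_c^{-2}d\rho^2+\rho^2g_{S^{n-1}}$, where $J_c=(1+c^2\rho^2)^{1/2}$. We regard radial functions as functions of $\rho$. As $c'\to c>0$, we have $J_{c'}/J_c\to1$ uniformly. Using a minimizer for one parameter, multiplied by a constant, as a competitor for the other, we see that $\cH_c$ is continuous on $(0,1]$. By \eqref{transplant} and Lemma~\ref{existence},
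\begin{equation}\label{smallc}
\cH_0\leq\cH_c+Cc^2.
\end{equation}

Let $0<c<1$, and let $u$ be a minimizing profile with multiplier $D$. Write $I_c=E_c+DQ-BP$, so that
\[
I_c(u)=|S^{n-1}|\int_0^\infty\Big[J_cv_\rho^2+J_c^{-1}\Big(\frac{2\mu_cv^2}{N-2}+\frac{2Dv}{N-1}-B\Big)\Big]v^{-N}\rho^k\,d\rho.
\]
We differentiate with respect to $c^2$, keeping $v(\rho)$ and $D$ fixed. Since $\partial_{c^2}\log J_c=1/(2\ell^2)$ is bounded,
\[
2\,\partial_{c^2}I_c(u)=\Big\langle\ell^{-2}\Big(v'^2+B-\frac{2Dv}{N-1}-\frac{2\mu_cv^2}{N-2}\Big)\Big\rangle-\frac{2nk\av{v^2}}{(N-1)(N-2)}.
\]
From $T=(N-1)\Delta v-Nk\ell v'-D-Kv$, \eqref{eqv} and \eqref{constants},
\[
\frac{2vT}{N(N-1)}=v'^2+B-\frac{2Dv}{N-1}-\frac{2\mu_cv^2}{N-2}-\frac{2k}{N-1}\Big(\ell vv'+\frac{c^2v^2}{N-2}\Big).
\]
Since $(\rho^k/\ell)'=\rho^k(n-c^2\ell^{-2})$, integration by parts gives
\[
\Big\langle\ell^{-2}\Big(\ell vv'+\frac{c^2v^2}{N-2}\Big)\Big\rangle=\frac{n}{N-2}\av{v^2}.
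\]
Consequently, by Lemma~\ref{positivity},
\begin{equation}\label{cDerivative}
\partial_{c^2}I_c(u)=\frac{\av{\ell^{-2}vT}}{N(N-1)}>0.
\end{equation}

For $c'$ near $c$, choose $a(c')>0$ so that $a(c')u$ satisfies the constraint on $\mathbb H^n_{c'}$. Then
\[
\cH_{c'}\leq I_{c'}(a(c')u)-Dy,
\]
with equality at $c'=c$. The function $a$ is differentiable and $u$ is a critical point of $I_c$. So the derivative of the right-hand side with respect to $c'^2$ at $c'=c$ is \eqref{cDerivative}. Hence $\cH_{c'}<\cH_c$ for $c'<c$ close to $c$.

It follows that, on any interval $[\varepsilon,c_1]\subset(0,1)$, the continuous function $\cH_c$ takes its minimum at $\varepsilon$. Letting $\varepsilon\to0$ and using \eqref{smallc}, we get $\cH_{c_1}\geq\cH_0$. The case $c_1=1$ follows by continuity.
\end{proof}

In the rest of this section $c=0$. Thus $\ell=1/r$, $\gamma=\kappa^2$ and $K=(N-1)\kappa^2$. We write
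\[
\beta=\frac Dm,\qquad\phi=\frac Tv,\qquad v_0=v(0),\qquad z=\frac{v''(0)-\beta}{v_0}.
\]
The definition of $T$ and equation \eqref{eqv}, evaluated at the origin, give
\begin{equation}\label{origin}
\phi(0)=mz-K,\qquad nz+\mu+\frac{N\beta}{v_0}=\frac{NB}{2v_0^2}.
\end{equation}

\begin{lemma}\label{phiMonotone}
For every profile, $\phi$ is nonincreasing and $\frac{m-1}{N-2}<z<1$.
\end{lemma}

\begin{proof}
Let $\tau=e/(rv')=t'/(rt)$, where $t=v'/r$. This is a smooth even function, positive for $r>0$. Using $rv''=v'(1+r^2\tau)$, we rewrite \eqref{system} as
\begin{gather}
\phi'=w\delta,\qquad\text{where }\delta:=(N-2)\phi-Nk\tau,\notag\\
r\tau'+(n+2)\tau+r^2\tau^2=\phi+\kappa^2.\label{tauEq}
\end{gather}
Put
\[
\alpha=n+2-\frac{Nk}{N-2}=3-\frac{2k}{N-2}>0,\qquad G=\kappa^2-\alpha\tau-r^2\tau^2.
\]
Then
\begin{gather*}
r\tau'=G+\frac{\delta}{N-2},\qquad G'=-(\alpha+2r^2\tau)\tau'-2r\tau^2,\\
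\delta'=(N-2)w\delta-Nk\tau'.
\end{gather*}
We draw two conclusions for $r>0$. If $G\geq0$ and $\delta\geq0$, then $G'<0$. If $\delta=0$, then $\delta'=-NkG/r$.

Suppose that $(r_1,r_2)$ is a component of $\{r>0:\delta(r)>0\}$. Since $\phi>0$, and $\phi\to0$ at infinity by Lemma~\ref{asymptotics}, we have $r_2<\infty$. Then $\delta(r_2)=0$ and $\delta'(r_2)\leq0$, so $G(r_2)\geq0$. Following $G$ backwards from $r_2$ and using the first conclusion, we get $G(r_1)>0$. If $r_1>0$, this contradicts $\delta(r_1)=0$ and $\delta'(r_1)\geq0$. If $r_1=0$, it contradicts $G(0)=-\delta(0)/(N-2)\leq0$. Therefore $\delta\leq0$, and $\phi$ is nonincreasing.

At the origin, $\delta(0)\leq0$ and \eqref{tauEq} give $(N+2m-4)\phi(0)\leq Nk\kappa^2$. Hence $0<\phi(0)\leq k\kappa^2$. By \eqref{origin},
\[
\frac{m-1}{N-2}<z\leq\frac{(m-1)(N+n-2)}{(N-1)(N-2)}=1-\frac{nk}{(N-1)(N-2)}.\qedhere
\]
\end{proof}

The linearization of \eqref{eqv} is
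\[
\cL\eta=\Delta\eta-Nw\eta'+Z\eta,\qquad Z=\frac N2\,\frac{v'^2+B}{v^2}+\mu.
\]
The function $Z$ is bounded, and $Z\geq\mu>0$.

\begin{lemma}\label{hMonotone}
For every profile, the function $h=(m+N\beta/v)/Z$ is strictly increasing.
\end{lemma}

\begin{proof}
Let $X=vZ=\Delta v+D+2\mu v$. By \eqref{DeltaPrime}, $X'=(\phi+K)v'$. Since $h=(mv+N\beta)/X$, we have $h'=v'\Theta/X^2$, where
\[
\Theta=mX-(mv+N\beta)(\phi+K),\qquad\Theta'=-(mv+N\beta)\phi'.
\]
We show that $\Theta>0$. Recall that $v$ increases to infinity and that $\phi'\leq0$. If $mv+N\beta$ has a zero, then $\Theta$ takes its minimum there, and this minimum equals $mX>0$.

Otherwise $N\beta/v_0>-m$ and $\Theta$ is nondecreasing. By \eqref{origin},
\[
\frac{\Theta(0)}{mv_0}=2\mu-(m-n)z+\frac{N\beta}{v_0}(1-z),
\]
where $1-z>0$. If $z>m/(N-1)$, then
\[
\frac{\Theta(0)}{mv_0}>2\mu-m+nz=n\Big(z-\frac m{N-1}\Big)>0.
\]
If $z\leq m/(N-1)$, we use instead $N\beta/v_0>-nz-\mu$, which follows from \eqref{origin} and $B>0$. This gives
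\[
\frac{\Theta(0)}{mv_0}>nz^2-mz+\mu(1+z).
\]
For $m=2$ we have $\mu=1/(n+1)$ and $z>1/n$, so the right-hand side equals $(nz-1)(z-\mu)>0$. For $m\geq3$ we use $\mu\geq(m-1)z/2$ and $z>(m-1)/(N-2)$. The right-hand side is then at least
\[
\frac z2\big((N+n-1)z-m-1\big)>\frac z2\,\frac{(m-3)(n-1)}{N-2}\geq0.\qedhere
\]
\end{proof}

Let $\cV$ be the space of radial $\eta$ with $\av{\eta^2+\eta'^2}<\infty$. Since $w$ is bounded, $\eta\mapsto v^{-N/2}\eta$ maps $\cV$ isomorphically onto $H^1_{\rm rad}(\R^n)$. Under this map, the Hessian of $E_0+DQ-BP$ at $u$ becomes a positive multiple of
\[
\fq(\eta,f)=\av{\eta'f'-Z\eta f},
\]
the form of the symmetric operator $-\cL$. In particular $\cL$ is Fredholm of index zero, because in the variable $u$ it is a compact perturbation of an isomorphism.

\begin{lemma}\label{linear}
Let $u$ be a profile of index one. Then $\cL$ has trivial kernel in $\cV$, and the solution $\chi\in\cV$ of $\cL\chi=m+N\beta/v$ satisfies $\av\chi>\av1$. Moreover, $B\av1>\beta\av v$.
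\end{lemma}

\begin{proof}
Let $\zeta=v-rv'$ and $W=2\mu v+D$. By Lemma~\ref{asymptotics}, the functions $1$, $v$ and $\zeta$ belong to $\cV$. We have
\begin{equation}\label{three}
\cL1=Z,\qquad\cL v=\frac{NB}v-D,\qquad\cL\zeta=W.
\end{equation}
The first two identities are immediate from \eqref{eqv}. For the third, observe that $v(\lambda r)/\lambda$ solves \eqref{eqv} with $\lambda^2\mu$ and $\lambda D$ in place of $\mu$ and $D$, and differentiate at $\lambda=1$. Integration by parts gives
\begin{equation}\label{moments}
\av{\zeta/v}=\frac mN\av1,\qquad\av\zeta=\frac{m-1}{N-1}\av v,\qquad\av{\zeta v}=\frac{m-2}{N-2}\av{v^2}.
\end{equation}
The identity $\av{\zeta\cL v}=\av{v\cL\zeta}$ therefore reads
\[
mB\av1=2\mu\av{v^2}+\frac{N+m-2}{N-1}D\av v.
\]
This proves $B\av1>\beta\av v$ when $\beta>0$. For $\beta\leq0$ that inequality is trivial.

We next show that
\begin{equation}\label{Wpositive}
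\av W>0.
\end{equation}
The function $f=v+\zeta$ has $f'=-re<0$ and $\av f>0$. By \eqref{three} and \eqref{moments},
\[
\av{fW}=\av{\zeta\cL f}=\av{\zeta(NB/v+2\mu v)}>0.
\]
Since $W$ is increasing, Chebyshev's inequality gives $\av f\av W\geq\av1\av{fW}>0$. This proves \eqref{Wpositive}.

Now let $\eta\in\cV$ solve $\cL\eta=\varepsilon Zh$, with $\varepsilon\in\{0,1\}$. Write $\eta=\eta_1+\eta_2+\text{const}$, where
\[
\eta_1'=\max\{\eta',0\},\qquad\eta_2'=\min\{\eta',0\},\qquad\av{Z\eta_1}=\av{Z\eta_2}=0.
\]
Both functions belong to $\cV$. Indeed, $\eta$ is smooth, and the weight $r^kv^{-N}$ has logarithmic derivative tending to $-N\kappa<0$, so Hardy's inequality on a half-line controls $\av{\eta_i^2}$. Since $\fq(1,1)<0$ and $\fq(1,\eta_1)=0$, the index assumption gives $\fq(\eta_1,\eta_1)\geq0$. Testing the equation with $\eta_1$, we obtain
\[
\fq(\eta_1,\eta_1)-\av{Z\eta_1\eta_2}+\varepsilon\av{Zh\eta_1}=0.
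\]
By Chebyshev's inequality for the measure $Z\,d\nu$ and Lemma~\ref{hMonotone}, the terms $-\av{Z\eta_1\eta_2}$ and $\varepsilon\av{Zh\eta_1}$ are also nonnegative. So all three terms vanish. It follows that $\eta$ is monotone, and that it is nonincreasing when $\varepsilon=1$.

Suppose that $\cL\eta=0$ and $\eta\ne0$. Then $\eta$ is not constant, and we may assume that it is nondecreasing. By \eqref{three},
\[
\av{Z\eta}=0,\qquad NB\av{\eta/v}=D\av\eta,\qquad\av{W\eta}=0.
\]
Chebyshev's inequality for $Z\,d\nu$ gives
\[
0<\av{Zh\eta}=m\av\eta+N\beta\av{\eta/v}=m\Big(1+\frac{\beta^2}B\Big)\av\eta.
\]
Applying it for $\nu$ and using \eqref{Wpositive}, we find $\av1\av{W\eta}\geq\av W\av\eta>0$, a contradiction. Hence the kernel is trivial.

The solution $\chi$ of $\cL\chi=Zh$ therefore exists and is nonincreasing. It is not constant, because $h$ is not. By \eqref{three} and \eqref{moments},
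\begin{equation}\label{conformalIdentity}
\av{\chi W}=\av{\zeta(m+N\beta/v)}=\frac{m(m-1)}{N-1}\av v+D\av1=\av W.
\end{equation}
Thus $\av1\av W=\av1\av{\chi W}<\av\chi\av W$, and \eqref{Wpositive} gives $\av\chi>\av1$.
\end{proof}

We can now prove the main result of this section. The passage from nondegeneracy to uniqueness by continuation follows a known pattern; compare \cite{FL}.

\begin{theorem}\label{actionTheorem}
For $c=0$ and every $(D,B)\in\R\times(0,\infty)$, there is exactly one profile $u_{D,B}$ of index one. Its action
\[
\cF(D,B)=E_0(u_{D,B})+DQ(u_{D,B})-BP(u_{D,B})
\]
is of class $C^2$, and its partial derivatives satisfy
\begin{equation}\label{Rinequality}
\cF_{DD}>0,\qquad\cR:=m\cF_{DD}-\frac{2D}m\cF_{DB}+2\cF_B>0.
\end{equation}
For all $y,B>0$, the equation $\cF_D(D,B)=y$ has a unique solution $D=\cD(y,B)$. The function $\cD$ is of class $C^1$, and
\begin{equation}\label{Legendre}
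\cH_0(y,B)+y\,\cD(y,B)=\cF(\cD(y,B),B).
\end{equation}
Finally, $\cD(y,B)$ has the sign of $y-Q(U)B^{-(N-1)/2}$, and
\begin{equation}\label{Fzero}
\cF(0,B)=\frac2{N-2}P(U)B^{-(N-2)/2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\mathcal S$ be the set of triples $(D,B,u)$ with $u$ a profile of index one. It is nonempty by Lemma~\ref{existence}. Apply the implicit function theorem in $H^1_{\rm rad}(\R^n)$ to \eqref{equ}, with the powers replaced by powers of $u_+$. By Lemma~\ref{linear}, the solutions near a point of $\mathcal S$ form a $C^1$ graph over $(D,B)$. They are positive by the maximum principle, and hence are profiles. They have index one, since the Morse index is locally constant near a nondegenerate solution.

The projection $\mathcal S\to\R\times(0,\infty)$ is proper. Indeed, let $(D,B)$ range over a compact set. By \eqref{origin},
\[
(nz+\mu)v_0^2+N\beta v_0=\frac{NB}2,
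\]
with $0<z<1$. So $v_0$ stays in a compact subset of $(0,\infty)$. Since $mz>K>\mu$, we also have
\[
Nv''(0)=(mz-\mu)v_0+\frac{NB}{2v_0}\geq\frac{NB}{2v_0}.
\]
The function $v'/r$ is increasing, and hence $v\geq v_0+Br^2/(4v_0)$. This gives
\[
u\leq C(1+r^2)^{-(N-2)/2}\in L^2\cap L^\infty,
\]
because $2(N-2)>n$. By \eqref{equ} and the compactness of the radial embeddings in $L^q$ and $L^p$, these profiles are precompact in $H^1$. Testing \eqref{equ} with $u$ shows that their norms are bounded away from zero. So every limit is a profile, and it has index one because the opposite condition is open.

Thus $\mathcal S$ is a covering of the connected set $\R\times(0,\infty)$. For $(D,B)=(0,1)$, equation \eqref{equ} is \eqref{eqU}, which has only the profile $U$. The covering therefore has one sheet.

We have $\cF_D=Q(u_{D,B})$ and $\cF_B=-P(u_{D,B})$, so $\cF\in C^2$. The derivatives $v_D,v_B\in\cV$ solve $\cL v_D=-1$ and $\cL v_B=N/(2v)$. Moreover,
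\[
\cF_{DD}=-2\av{v_D},\qquad\cF_{DB}=-2\av{v_B},\qquad\cF_B=-\av1.
\]
The function in Lemma~\ref{linear} is $\chi=-mv_D+2\beta v_B$. Hence $\cR=2\av{\chi-1}>0$. By \eqref{three} and the injectivity of $\cL$, we have $v=Dv_D+2Bv_B$. Eliminating $v_B$ and using Lemma~\ref{linear}, we get
\[
\frac m2\Big(1+\frac{\beta^2}B\Big)\cF_{DD}=\av\chi-\frac\beta B\av v>\av1-\frac\beta B\av v>0.
\]

Given $y$ and $B$, the minimizer of Lemma~\ref{existence} equals $u_{D,B}$ for some $D$, and $\cF_D(D,B)=y$. Since $\cF_{DD}>0$, this $D$ is unique and is a $C^1$ function of $(y,B)$. Identity \eqref{Legendre} follows. Finally, $u_{0,B}=B^{-(N-2)/4}U$ and $E_0(U)=\frac N{N-2}P(U)$. This gives \eqref{Fzero} and $\cF_D(0,B)=Q(U)B^{-(N-1)/2}$, which determines the sign of $\cD$.
\end{proof}

\section{Sharp Sobolev inequality}\label{secSharp}

In this section we choose the field in the square \eqref{introSquare} and prove Theorems~\ref{sharp} and~\ref{groundStates}. On $[0,\pi]$ we use the probability measure
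\[
d\fm=\frac{\sin^{m-1}\theta}{c_m}\,d\theta,\qquad c_m=\int_0^\pi\sin^{m-1}\theta\,d\theta,
\]
and we write $\operatorname{div}\xi=\xi'+(m-1)\xi\cot\theta$. We call $\xi\in C^1(0,\pi)$ \emph{regular} if $\xi/\sin\theta$ and $\operatorname{div}\xi$ are bounded.

\begin{lemma}\label{shooting}
For every continuous $y^*:[0,\pi]\to(0,\infty)$, there are $b>0$ and a regular $\xi$ such that
\begin{equation}\label{riccati}
\operatorname{div}\xi=\cD(y^*,b+\xi^2)\qquad\text{in }(0,\pi).
\end{equation}
\end{lemma}

\begin{proof}
For each $b>0$, the equation
\[
\xi(\theta)=\sin^{1-m}\theta\int_0^\theta\sin^{m-1}s\;\cD\big(y^*(s),b+\xi(s)^2\big)\,ds
\]
has a unique bounded solution near $0$, by the contraction principle. It satisfies $\xi=O(\theta)$ and depends continuously on $b$.

By Theorem~\ref{actionTheorem}, $\cD(y^*,B)>0$ on $[0,\pi]$ for all large $B$. Hence $(\xi\sin^{m-1}\theta)'\geq-C\sin^{m-1}\theta$, locally uniformly in $b$. So either $\xi$ extends to $\pi/2$, and we put $L(b)=\xi(\pi/2)$, or it blows up to $+\infty$, and we put $L(b)=+\infty$. The same lower bound shows that a solution which is large at some point stays large up to $\pi/2$. Therefore $L:(0,\infty)\to(-\infty,+\infty]$ is continuous.

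For large $b$ we have $L(b)>0$. For small $b$ we have $\cD(y^*,b)<0$ on $[0,\pi]$. In this case $\xi$ is initially negative and cannot return to zero, so $L(b)<0$.

Let $\tilde\xi$ and $\tilde L$ be the corresponding objects for $y^*(\pi-\cdot)$. By the intermediate value theorem, there is $b$ with $L(b)+\tilde L(b)=0$, and both values are finite. Extending $\xi$ to $[\pi/2,\pi)$ by $-\tilde\xi(\pi-\theta)$ gives the required solution.
\end{proof}

The next lemma is an instance of Hilbert's invariant integral, and it is where \eqref{Rinequality} enters.

\begin{lemma}\label{calibration}
For every $b>0$ and every regular $\xi$,
\[
\int_0^\pi\cF(\operatorname{div}\xi,b+\xi^2)\,d\fm\geq\cF(0,b),
\]
with equality only if $\xi\equiv0$.
\end{lemma}

\begin{proof}
For $t\in\R$, put $\Pi(t,\theta)=(mt\cos\theta,\,b+t^2\sin^2\theta)$ and
\begin{align*}
H(t,\theta)&=\sin^m\theta\int_0^t\cF_D(\Pi(s,\theta))\,ds,\\
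\Gamma(t,\theta)&=\sin^{m-1}\theta\,\cF(\Pi(t,\theta))-\partial_\theta H(t,\theta).
\end{align*}
With all derivatives of $\cF$ evaluated at $\Pi(t,\theta)$, we compute
\begin{align*}
\partial_t\Gamma
&=\sin^{m-1}\theta\,\big(m\cos\theta\,\cF_D+2t\sin^2\theta\,\cF_B\big)-m\sin^{m-1}\theta\cos\theta\,\cF_D\\
&\qquad-\sin^m\theta\,\big(-mt\sin\theta\,\cF_{DD}+2t^2\sin\theta\cos\theta\,\cF_{DB}\big)\\
&=t\sin^{m+1}\theta\;\cR(\Pi(t,\theta)).
\end{align*}
Since $\cR>0$, it follows that $\Gamma(t,\theta)>\Gamma(0,\theta)=\sin^{m-1}\theta\,\cF(0,b)$ for $t\ne0$ and $0<\theta<\pi$.

Now take $t(\theta)=\xi(\theta)/\sin\theta$. Then $\operatorname{div}\xi=mt\cos\theta+t'\sin\theta$. By the convexity of $\cF$ in $D$,
\begin{align*}
\sin^{m-1}\theta\,\cF(\operatorname{div}\xi,b+\xi^2)
&\geq\sin^{m-1}\theta\,\cF(\Pi)+t'\sin^m\theta\,\cF_D(\Pi)\\
&=\Gamma(t(\theta),\theta)+\frac d{d\theta}H(t(\theta),\theta).
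\end{align*}
Since $t$ is bounded, $H(t(\theta),\theta)$ tends to zero at both endpoints. Integration proves the lemma.
\end{proof}

We also need the L\'evy--Gromov inequality \cite[Appendix C]{Gromov}. It states that, if $\Ric_g\geq(m-1)g$ and $A\subset M$ has $|A|=|M|\,\fm([0,\theta])$, then the perimeter of $A$ is at least $|M|\sin^{m-1}\theta/c_m$. It was used for Yamabe constants of products in \cite{Petean}.

\begin{proof}[\textbf{Proof of Theorem~\ref{sharp}}]
Write $u_\omega=u(\omega,\cdot)$ and
\[
K_u(\omega)=\frac4{(N-2)^2}\int_{\Hc}|\nabla_Mu(\omega,x)|^2dx,\qquad
\cE(u)=\int_M\big(K_u(\omega)+E_c(u_\omega)\big)d\omega.
\]
The left-hand side of \eqref{sharpIneq} equals $(N-1)(N-2)\cE(u)$. So the assertion is
\begin{equation}\label{goal}
\cE(u)\geq\frac N{N-2}\big(|M|P(U)\big)^{2/N}\|u\|_p^2.
\end{equation}
The proof has three steps.

\emph{Step 1. The inequality.}
By density we may assume that $u\in C_c^\infty(M\times\Hc)$. Adding an arbitrarily small function of $x$ with disjoint support, we may also assume that no slice $u_\omega$ vanishes identically. Then $y(\omega)=Q(u_\omega)$ is a positive $C^1$ function, and
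\[
\nabla y=\frac4{N-2}\int_{\Hc}|u|^{p/2-1}u\,\nabla_Mu\,dx.
\]
For every $\Xi\in T_\omega M$ we therefore have
\begin{equation}\label{square}
K_u(\omega)+\Xi\cdot\nabla y+|\Xi|^2P(u_\omega)
=\int_{\Hc}\Big|\frac2{N-2}\nabla_Mu+|u|^{p/2-1}u\,\Xi\Big|^2dx\geq0.
\end{equation}
Choose $\Xi$ of length $s\geq0$, pointing opposite to $\nabla y$. By \eqref{defH} and Lemma~\ref{comparison}, for all $b>0$ and $s\geq0$,
\begin{equation}\label{pointwise}
K_u(\omega)+E_c(u_\omega)-bP(u_\omega)\geq s|\nabla y(\omega)|+\cH_0\big(y(\omega),b+s^2\big).
\end{equation}

Let $y^*$ be the nonincreasing function on $[0,\pi]$ whose distribution under $\fm$ is that of $y$ under $d\omega/|M|$. It is continuous because $M$ is connected. Take $b$ and $\xi$ from Lemma~\ref{shooting}.

For all but countably many $\lambda\in(\min y,\max y)$, the equation $y^*(\theta)=\lambda$ has a unique solution $\theta_\lambda$. For these values put $s(\lambda)=|\xi(\theta_\lambda)|$, and put $s(\lambda)=0$ otherwise. Then $s(y^*)\leq|\xi|$. Since $\cH_0$ is nonincreasing in its second argument,
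\begin{equation}\label{partOne}
\frac1{|M|}\int_M\cH_0\big(y,b+s(y)^2\big)d\omega\geq\int_0^\pi\cH_0(y^*,b+\xi^2)\,d\fm.
\end{equation}
The coarea formula, the L\'evy--Gromov inequality and an integration by parts for Stieltjes integrals give
\begin{equation}\label{partTwo}
\begin{aligned}
\frac1{|M|}\int_Ms(y)|\nabla y|\,d\omega
&\geq\frac1{c_m}\int_{\min y}^{\max y}|\xi(\theta_\lambda)|\sin^{m-1}\theta_\lambda\,d\lambda\\
&\geq-\frac1{c_m}\int_0^\pi\xi\sin^{m-1}\theta\,dy^*(\theta)
=\int_0^\pi y^*\operatorname{div}\xi\,d\fm.
\end{aligned}
\end{equation}

We integrate \eqref{pointwise} over $M$ with $s=s(y(\omega))$. Using \eqref{partOne}, \eqref{partTwo}, \eqref{riccati}, \eqref{Legendre} and Lemma~\ref{calibration}, we obtain
\begin{equation}\label{chain}
\begin{aligned}
\frac{\cE(u)-b\|u\|_p^p}{|M|}
&\geq\int_0^\pi\big(\cH_0(y^*,b+\xi^2)+y^*\operatorname{div}\xi\big)d\fm\\
&=\int_0^\pi\cF(\operatorname{div}\xi,b+\xi^2)\,d\fm\geq\cF(0,b).
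\end{aligned}
\end{equation}
By \eqref{Fzero} and the inequality between weighted arithmetic and geometric means,
\[
\cE(u)\geq b\|u\|_p^p+\frac{2|M|P(U)}{N-2}\,b^{-(N-2)/2}
\geq\frac N{N-2}\big(|M|P(U)\big)^{2/N}\|u\|_p^2.
\]
This is \eqref{goal}.

\emph{Step 2. Optimality for $c=0$.}
For $u(\omega,x)=U(x-x_0)$ we have
\[
\cE(u)=\frac N{N-2}|M|P(U),\qquad\|u\|_p^p=|M|P(U).
\]
Hence these functions and their multiples give equality in \eqref{goal}.

\emph{Step 3. Equality cases for $c=0$.}
Let $u\ne0$ give equality. After multiplication by a constant, both $u$ and $|u|$ solve \eqref{problem}. They are of class $C^2$ by Trudinger's regularity theorem \cite{Trudinger}, and $|u|>0$ by the strong maximum principle. So we may assume that $u>0$.

The $L^p$ norm of $u$ on unit balls tends to zero as $|x|\to\infty$. Moser iteration then gives $u\to0$ uniformly as $|x|\to\infty$. Comparison with $Ce^{-\varepsilon|x|}$, for small $\varepsilon>0$, and interior estimates show that $u$ and $\nabla u$ decay exponentially. Therefore $y$ is positive and of class $C^1$, and Step~1 applies to $u$ itself.

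Every inequality in Step~1 must now be an equality. By Lemma~\ref{calibration} and \eqref{chain}, $\xi\equiv0$, so $s\equiv0$. Equality in \eqref{pointwise} with $s=0$ forces $K_u=0$. Hence $u$ is independent of $\omega$, and it is a positive solution of \eqref{eqU} tending to zero. It follows that $u=U(\cdot-x_0)$ for some $x_0\in\R^n$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{groundStates}}]
Let $u\ne0$ solve \eqref{problem}. Testing the equation with $u$ gives $\cE(u)=\frac N{N-2}\|u\|_p^p$. By \eqref{goal},
\[
\|u\|_p^p\geq|M|P(U).
\]
Equality holds exactly when $u=aU(\cdot-x_0)$, and the equation then forces $a=\pm1$. These functions do solve \eqref{problem}, so they are precisely the ground states. If $\Ric_g=(m-1)g$, the left-hand side of \eqref{sharpIneq} with $c=0$ is the numerator of the Yamabe quotient. The formula for $Y(M\times\R^n)$ follows.
\end{proof}

\section{Final remarks}\label{secFinal}

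\noindent\textbf{The conformally flat cases.}
The product $S^m\times\Hc$ is conformal to an open subset of $S^N$ when $n=1$ or $c=1$. The extremals then depend on the compact variable through the conformal group, and the strict inequalities of Section~\ref{secSlices} degenerate. For instance, when $n=1$ the profiles are $v=a\cosh r-\beta$ with $a^2=B+\beta^2$, and one finds $T=0$, $h=1$ and $\cR=0$. The fields $\xi=t\sin\theta$ behind Lemma~\ref{calibration} are the conformal fields of $S^m$. For $n\geq2$ they no longer correspond to solutions, but they still calibrate the problem. The exact value of the scalar curvature term is essential in \eqref{conformalIdentity}, where we used $2\mu=m(m-1)/(N-1)$.

\medskip
\noindent\textbf{Beyond Einstein factors.}
The geometry of $M$ enters only through the isoperimetric comparison in \eqref{partTwo}. Theorem~\ref{sharp} therefore holds for every closed connected manifold whose normalized isoperimetric profile dominates that of $S^m$. We do not settle the conjecture of \cite{AFP} for general non-Einstein Yamabe metrics. For $0<c<1$ we obtain the lower bound needed in Corollary~\ref{corSurgery}, but not the value of $Y(S^m\times\Hc)$. The restriction on $(N,j)$ in that corollary comes only from the cited estimate \eqref{surgeryconstant}.

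\begin{thebibliography}{99}

\bibitem{AFP} K. Akutagawa, L. A. Florit and J. Petean, \emph{On Yamabe constants of Riemannian products}, Comm. Anal. Geom. 15 (2007).

\bibitem{ADH1} B. Ammann, M. Dahl and E. Humbert, \emph{Smooth Yamabe invariant and surgery}, J. Differential Geom. 94 (2013).

\bibitem{ADH2} B. Ammann, M. Dahl and E. Humbert, \emph{Square-integrability of solutions of the Yamabe equation}, Comm. Anal. Geom. 21 (2013).

\bibitem{ADH4} B. Ammann, M. Dahl and E. Humbert, \emph{The conformal Yamabe constant of product manifolds}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem{ADH3} B. Ammann, M. Dahl and E. Humbert, \emph{Low-dimensional surgery and the Yamabe invariant}, J. Math. Soc. Japan 67 (2015).

\bibitem{Baernstein} A. Baernstein II, \emph{Symmetrization in Analysis}, Cambridge University Press, 2019.

\bibitem{DD} M. Del Pino and J. Dolbeault, \emph{Best constants for Gagliardo--Nirenberg inequalities and applications to nonlinear diffusions}, J. Math. Pures Appl. 81 (2002).

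\bibitem{DEL12} J. Dolbeault, M. J. Esteban and M. Loss, \emph{Symmetry of extremals of functional inequalities via spectral estimates for linear operators}, J. Math. Phys. 53 (2012).

\bibitem{DEL16} J. Dolbeault, M. J. Esteban and M. Loss, \emph{Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces}, Invent. Math. 206 (2016).

\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. in Math. Suppl. Stud. 7A, Academic Press, 1981.

\bibitem{Gromov} M. Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

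\bibitem{HP} G. Henry and J. Petean, \emph{On Yamabe constants of products with hyperbolic spaces}, J. Geom. Anal. 25 (2015).

\bibitem{Kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989).

\bibitem{LeBrun} C. LeBrun, \emph{Yamabe constants and the perturbed Seiberg--Witten equations}, Comm. Anal. Geom. 5 (1997).

\bibitem{LMZ} B. Li, J. Mederski and X. Zeng, \emph{Ground states and sharp logarithmic Sobolev inequalities for logarithmic Schr\"odinger equations with partial confinement}, arXiv:2610.13887.

\bibitem{Obata} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).

\bibitem{Petean} J. Petean, \emph{Isoperimetric regions in spherical cones and Yamabe constants of $M\times S^1$}, Geom. Dedicata 143 (2009).

\bibitem{PR1} J. Petean and J. M. Ruiz, \emph{Isoperimetric profile comparisons and Yamabe constants}, Ann. Global Anal. Geom. 40 (2011).

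\bibitem{PR2} J. Petean and J. M. Ruiz, \emph{On the Yamabe constants of $S^2\times\R^3$ and $S^3\times\R^2$}, Differential Geom. Appl. 31 (2013).

\bibitem{PR3} J. Petean and J. M. Ruiz, \emph{Stable solutions of the Yamabe equation on non-compact manifolds}, arXiv preprint, 2015.

\bibitem{Trudinger} N. S. Trudinger, \emph{Remarks concerning the conformal deformation of Riemannian structures on compact manifolds}, Ann. Scuola Norm. Sup. Pisa 22 (1968).

\end{thebibliography}

\end{document}
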